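# The K(π,1) theorem for elliptic and extended Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the regular orbit space of the extended Weyl group of every symmetrizable generalized Cartan matrix is aspherical. In particular, the regular orbit spaces of elliptic Weyl groups are K(π,1) spaces. So are the discriminant complements of the simple elliptic and cusp hypersurface singularities.

## 1. Introduction

Let $\mathsf A=(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix, with root lattice $\Lambda=\bigoplus\mathbb Z\alpha_i$, Weyl group $W$ and real roots $\Delta$. For $y\in\operatorname{Hom}(\Lambda,\mathbb R)$ put $J(y)=\{i\in I:y(\alpha_i)=0\}$. The open Tits cone $\mathfrak T$ is the $W$-orbit of the set of $y$ such that all $y(\alpha_i)\ge0$ and $J(y)$ is of finite type. Put
$$\Omega(\mathsf A)=\{z\in\operatorname{Hom}(\Lambda,\mathbb C):\ \operatorname{Im}z\in\mathfrak T,\ \ z(\alpha)\notin\mathbb Z\text{ for all }\alpha\in\Delta\}.$$
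Up to a vector space factor, $\Omega(\mathsf A)$ is a covering of Looijenga's regular orbit space of $W$ extended by the coroot lattice [Lo2]. The fundamental group of that orbit space is van der Lek's *extended Artin group* [vdL].

**Theorem A.** *If $\mathsf A$ is symmetrizable, the universal cover of $\Omega(\mathsf A)$ is contractible.*

Affine matrices give the elliptic root systems of K. Saito [Sa1]. In codimension one, Satake [Sat] constructed a Frobenius structure on their orbit spaces, parallel to that of a finite Coxeter group. The next result, in his notation, is the elliptic counterpart of Deligne's theorem [De]. It holds in every codimension.

**Theorem B.** *For every marked elliptic root system $(R,a)$ with $R/\mathbb Ra$ reduced, the regular orbit space $(\tilde{\mathbb E}\setminus\bigcup_{\alpha\in R}H_\alpha)/\tilde W$ is a $K(\pi,1)$.*

**Corollary C.**
1. *Extended Artin groups of symmetrizable type, including the elliptic Artin groups of Theorem B, are torsion free and have finite cohomological dimension.*
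2. *For an elliptic curve $\mathcal E$ and a finite reduced root system with coroot lattice $Q^\vee$, the complement of the root divisors in $\mathcal E\otimes Q^\vee$ is aspherical.*
3. *The discriminant complements of the singularities $\tilde E_6,\tilde E_7,\tilde E_8$ and of all cusp singularities $T_{p,q,r}$ are aspherical.*

**Previous results.** For $\mathsf A$ of finite type, Theorem A is the $K(\pi,1)$ theorem for affine Artin groups of Paolini and Salvetti [PS]. Elliptic cases that reduce to configuration spaces of surfaces, such as type $A$, are classical. Allcock [Al] proved Corollary C(3) conditionally on a CAT(0) conjecture for Coxeter arrangements.

In the opposite direction, Saito [Sa2] conjectured from the failure of cancellation in elliptic Artin monoids that the spaces in Theorem B have higher homotopy, and constructed candidate classes in $\pi_2$. Theorem B shows that these classes vanish.

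The $K(\pi,1)$ conjecture for ordinary Artin groups was recently proved in [OAI]. For infinite $W$, the spaces $\Omega(\mathsf A)$ are not the Coxeter arrangement complements treated there.

**Method.** The strategy of §4 is that of [OAI]: a framing vertex, harmonic heights, a convexity lemma, a two-point estimate, and an obstruction to isolated layers. There the residues are governed by Artin groups of finite type. Here they are governed by *affine* Artin groups, and the relevant hearts do not have finite length.

We realize a covering of $\Omega(\mathsf A)$, up to homotopy, by stability conditions on a configuration of $(-2)$-curves. We then run a height argument twice. The first run proves an unwinding theorem for affine braid groups (Theorem 5.1), which replaces finite type Garside theory in the second run. No result of [OAI] or [PS] is used in the proofs.

Posets are identified with their order complexes. We use McCord's theorem [Mc]: if a space is covered by contractible open sets and every point lies in a smallest one, then it is weakly equivalent to the poset of these sets.

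## 2. Marked hearts

Let $D$ be a dg-enhanced triangulated category over an algebraically closed field. Assume that $\operatorname{Hom}^*(E,F)$ is finite-dimensional and that $\operatorname{Hom}(E,F)\cong\operatorname{Hom}^2(F,E)^*$ functorially. The Euler form $\chi$ is symmetric. Write $E\perp F$ if $\operatorname{Hom}^*(E,F)=0$.

For $A,B$ in the heart of a bounded t-structure, $\operatorname{Hom}^j(A,B)$ vanishes unless $0\le j\le2$. Hence
$$\operatorname{Hom}^1(A,B)=0\ \Longrightarrow\ \chi(A,B)\ge0,\ \text{ with equality only if }A\perp B.\tag{2.1}$$

An object $S$ is *spherical* if $\operatorname{Hom}^*(S,S)$ is one-dimensional in degrees $0$ and $2$ and zero otherwise. It defines a twist autoequivalence $T_S$ [ST].

**Lemma 2.1.** *Let $E\in D^{\le0}$, $A=H^0E$ and $j<0$. If $\operatorname{Hom}^1(A,H^jE)\ne0$, then some nonzero, noninvertible morphism $E\to E[j+1]$ factors through $A$.*

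*Proof.* A nonzero $\xi:A\to (H^jE)[1]$ lifts to $(\tau^{\le j}E)[j+1]$, since the obstructions have degree at least $3$. The lift stays nonzero after composing with $E\to A$, because $\operatorname{Hom}(\tau^{<0}E,H^jE)=0$. It stays nonzero after composing with the map to $E[j+1]$, because $\operatorname{Hom}(E,(\tau^{>j}E)[j])=0$. The composite vanishes on $H^0$, so it is not invertible. ∎

A **marked heart** $h=(\mathcal P,(S_i)_{i\in\Sigma})$ is the heart of a bounded t-structure with finitely many distinct simple spherical objects whose extension closure $\mathcal A$ is a torsion class. Let $\mathcal F$ be the torsion-free class. Let $N$ be the thick subcategory of objects with all cohomology in $\mathcal A$. The *type* of $h$ is that of the Cartan matrix $\chi(S_i,S_j)$.

Give $\mathcal A[k]$ phase $k+1$ and $\mathcal F[k]$ phase $k+\frac12$. Every object $G$ has a canonical filtration with factors $G_\phi$ of decreasing phases. We use two operations on marked hearts.

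* *Restriction* keeps only a subset of the $S_i$.
* The *dual* of $h$ is the tilted heart $\langle\mathcal F,\mathcal A[-1]\rangle$ with the simple objects $S_i[-1]$, viewed in $D^{op}$. Duality replaces each phase $\phi$ by $1-\phi$.

For $S=S_i$ we have
$$T_SD^{\le0}=\langle D^{\le0},S[-1]\rangle,\qquad T_S^{-1}D^{\le0}=\{G\in D^{\le0}:\operatorname{Hom}(G,S)=0\}.\tag{2.2}$$
Indeed, let $G\in D^{\le0}$. The triangle defining $T_S$ gives $T_SG\in\langle D^{\le0},S[-1]\rangle$. The triangle defining $T_S^{-1}$ gives $T_S^{-1}G\in D^{\le0}$, since $H^0G\to\operatorname{Hom}(G,S)^*\otimes S$ is onto. As $T_SS=S[-1]$, the first formula follows. The same argument for $D^{\ge0}$ gives the second.

By (2.2) and its dual, replacing $h$ by $T_S^{\pm1}h$ changes the objects $H^kG$ and $G_\phi$ only by shifts of copies of $S$. The **orbit** of $h$ means its orbit under the group generated by the $T_{S_i}$. We write $\mathcal X(h)$ for the poset, under inclusion, of the subsets of this orbit of the form
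$$\langle T_{S'_j}:j\in J\rangle\, h',$$
where $h'=(\mathcal P',(S_i'))$ is in the orbit and $J\subset\Sigma$ is of finite type.

**Definitions.**
* A pair $(E,F)$ is **$N$-separated** if no nonzero morphism $E\to F[j]$ with $j\le0$ factors through an object of $N$.
* $E$ is an **$N$-brick** if $(E,E)$ is $N$-separated. A spherical object outside $N$ is an $N$-brick.
* $(E,F)$ is **admissible** if it is $N$-separated, $E$ and $F$ are $N$-bricks, and $H^kE,\,H^{-k}F\in N$ for all $k>0$.
* $h$ **unwinds** $(E,F)$ if all phases of $E$ are $>0$ and all phases of $F$ are $<1$. Equivalently, $E\in D^{\le0}$, $F\in D^{\ge0}$ and $\operatorname{Hom}(S_i,F)=0$ for all $i$.
* $h$ has **property (U)** if every admissible pair is unwound by some member of its orbit.

Duality exchanges the roles of $E$ and $F$ in these definitions.

**Lemma 2.2.** *A marked heart of finite type has property (U).*

*Proof.* Choose $m,n\ge0$ with $E\in D^{\le m}$ and $F\in D^{\ge-n}$. Suppose that $\operatorname{Hom}(S[n],F)\ne0$ for a marked simple $S$. Then $\operatorname{Hom}(E,S[-m])=0$. Otherwise the composite $E\to S[-m]\to F[-m-n]$ would be nonzero on $H^m$, contrary to separation. By (2.2), replacing $h$ by $T_S^{-1}h$ preserves both bounds. Repeat this step as long as possible.

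Let $\mathcal P_0$ be the initial heart. If the current heart is a tilt of $\mathcal P_0$, then $S$ lies in $\mathcal P_0$ or $\mathcal P_0[1]$. The second case is excluded by $\operatorname{Hom}(S[n],F)\neq0$. Thus $S\in\mathcal P_0$, and the next heart is again a tilt of $\mathcal P_0$. Each step therefore reflects in a current simple root that is positive in the initial basis. It increases length in a finite Weyl group, so the process stops.

If $n>0$, we now have $H^{-n}F=0$ and can lower $n$. Eventually all phases of $F$ are $<1$. The dual procedure, with $m=0$, makes all phases of $E$ positive and preserves this condition on $F$. ∎

**Lemma 2.3.** *Suppose that all restrictions of $h$ have (U). Let $E$ be an $N$-brick with $H^kE\in N$ for $k>0$. Then the orbit contains a heart in which $E\in D^{\le0}$ and, for all $i$ and $j$,*
$$S_i\perp H^lE\ \text{ for all }l<j\quad\Longrightarrow\quad\operatorname{Hom}(S_i,H^jE)=0.\tag{2.3}$$

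*Proof.* First unwind $(E,0)$. Condition (2.3) holds for $j\ll0$. Suppose it holds for all indices below some $j\le0$. Let $\Sigma'$ be the set of $i$ satisfying its hypothesis for $j$, and $N'$ the corresponding subcategory. Put $F=(\tau^{\ge j}E)[j]$.

Since $\tau^{<j}E\perp N'$, morphisms from objects of $N'$ to $F[t]$ lift to $E[j+t]$. Hence $(E,F)$ is $N'$-separated. Likewise, a morphism $F\to F[t]$ through $N'$, with $t\le0$, vanishes after composing with $E[j]\to F$. It then factors through $(\tau^{<j}E)[j+1]$, so it is zero for degree reasons. Thus $(E,F)$ is admissible for the restriction to $\Sigma'$. Unwind it.

The twists used fix the objects $H^lE$ with $l<j$. These objects remain cohomology objects of $E$, and their Hom spaces with the marked simples are unchanged. So (2.3) persists below $j$ and now holds for $j$. ∎

Call $h$ **tame** if it satisfies the following two conditions.

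* **(T1)** Every component of its Cartan matrix is of finite or affine type, and the null roots lie in the radical of $\chi$ on $K_0(D)$.
* **(T2)** For every $J\subset\Sigma$ of finite type and each $\epsilon\in\{1,2\}$, there is a spherical $L\in\mathcal F$ such that, for all $i\in J$, $\operatorname{Hom}^k(S_i,L)\ne0$ exactly when $k=\epsilon$.

Restrictions and duals of tame marked hearts are tame.

## 3. A space of stability conditions

Through §6, $\mathsf A$ is symmetric. Adjoin a vertex $*$ with $a_{i*}=-1$ for all $i\in I$. Let $\Lambda_*=\Lambda\oplus\mathbb Z\alpha_*$, with the form $(\alpha_i,\alpha_j)=a_{ij}$. We never reflect in $\alpha_*$.

### The surface

Work over $\overline{\mathbb Q}$. Orient the graph on $I\cup\{*\}$ that has $-a_{ij}$ edges between distinct vertices $i$ and $j$. For each vertex $i$, take the formal completion of $T^*\mathbb P^1$ along its zero section $C_i$, with Darboux coordinates $(t_i,p_i)$. Remove distinct points $t_i=c_{e,i}$, one for each edge $e$ at $i$.

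For each edge $e:i\to j$, glue in a Zariski neighbourhood of the origin in the completion of $\mathbb A^2$ along $uv=0$, using
$$(t_i-c_{e,i},\,p_i)=(u,v)\ \text{ on }u\ne0,\qquad (t_j-c_{e,j},\,p_j)=(v,-u)\ \text{ on }v\ne0.$$
This gives a smooth symplectic formal surface $X$. Its reduced scheme is a projective curve $\bigcup C_i$ with $C_i\cdot C_j=-a_{ij}$.

Let $\mathcal C$ be the category of coherent sheaves on $X$ killed by a power of the ideal of this curve, and put $D=D^b(\mathcal C)$. By Serre duality (see [AJL] for formal schemes), $D$ satisfies the assumptions of §2. Let $c(E)\in\Lambda_*$ be the support cycle of $E$ and $n(E)$ its Euler characteristic. Then $\chi(E,F)=(c(E),c(F))$. For $J\subset I$, let $N_J$ consist of the objects supported on $C_J=\bigcup_{j\in J}C_j$.

*The cohomology sheaves of a spherical object $G$ are pure of dimension one.* To see this, use the spectral sequence
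$$\bigoplus_k\operatorname{Hom}^p(H^kG,H^{k+q}G)\Rightarrow\operatorname{Hom}^{p+q}(G,G).$$
Its column $p=1$ survives, so each $H^kG$ is rigid. By Mukai's lemma [HMS, Lemma 2.7], the maximal zero-dimensional subsheaf $T$ of $H^kG$ is rigid as well. Since $\chi(T,T)=0$, it vanishes.

### The covering

We follow the method of [Br2]. Put
$$\Phi=\{y\in\operatorname{Hom}(\Lambda_*,\mathbb R):y(\alpha_*)>0,\ y(\alpha_i)\ge0,\ J(y)\text{ of finite type}\},$$
$$\Omega_*=\{z\in\operatorname{Hom}(\Lambda_*,\mathbb C):\operatorname{Im}z\in W\Phi,\ z(\alpha)\notin\mathbb Z\text{ for }\alpha\in\Delta\}.$$
The projection $\Omega_*\to\Omega(\mathsf A)$ is a bundle of half-planes, hence a homotopy equivalence. Let $\Omega_\Phi\subset\Omega_*$ be the subset where $\operatorname{Im}z\in\Phi$.

Let $\operatorname{Stab}$ be the space of stability conditions on $D$ with the support property and with central charge of the form $Z(E)=z(c(E))-n(E)$. It is Hausdorff and the map to $z$ is a local homeomorphism. Local sections exist on balls whose radius depends only on the constant in the support property [Br1, Ba]. We write $P$ for the slicing.

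When $\operatorname{Im}z$ is interior to $\Phi$, slope stability gives a point $s(z)\in\operatorname{Stab}$ with heart $\mathcal C$. Let $\mathsf B$ be the group generated by the twists in the sheaves $\mathcal O_{C_i}(m)$, for $i\in I$ and $m\in\mathbb Z$.

**Proposition 3.1.**

(a) *The section $s$ extends continuously to $\Omega_\Phi$.*

(b) *Let $z\in\Omega_\Phi$ and $J=J(\operatorname{Im}z)$. The heart $P(0,1]$ of $s(z)$, with the simple objects of $\mathcal A=P(1)\cap N_J$, is a marked heart. The classes of these simples are the simple affine roots of the alcove of $J$ containing $\operatorname{Re}z$. The marked heart depends only on $J$ and this alcove, and $\mathcal C$ is its tilt at a torsion class contained in $\mathcal A$.*

(c) *The set $M=\mathsf B\cdot s(\Omega_\Phi)$ is a connected covering space of $\Omega_*$.*

*Proof.* (a) It suffices to prove the support property uniformly for interior $z$ near a given $z_0\in\Omega_\Phi$. A stable sheaf has $(c,c)\le2$. Write $c=c'+c''$, with $c'$ supported on $J=J(\operatorname{Im}z_0)$ and $c''$ supported off $J$.

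If $c''=0$, then $c$ is zero or one of finitely many roots, and $z_0$ is nonintegral on those roots. If $c''\neq0$, definiteness on $J$ gives $\|c'\|\le\text{const}\,\|c''\|$, while $\operatorname{Im}Z\ge\text{const}\,\|c''\|$. In both cases $\|(c,n)\|\le\text{const}\,|Z|$.

(b) Continuity of phases gives
$$P(>0)\subset D_{\mathcal C}^{\le0}\subset P(\ge0),\qquad P(<1)\subset D_{\mathcal C}^{\ge0}\subset P(\le1).$$
It follows that the objects with only integer phases are those whose cohomology sheaves have $\operatorname{Im}Z=0$. They form the orthogonal sum of $N_J$ and the objects with finite support off $C_J$. Thus $\mathcal A$ is a finite length heart in $N_J$ and a torsion class in $P(0,1]$, and $\mathcal C$ is a tilt as stated.

A simple object of $\mathcal A$ with $c=0$ would be orthogonal to all the other simples, so it would generate a direct factor of $N_J$. This is impossible, because $N_J$ is generated by the indecomposable objects $\mathcal O_{C_j}(m)$, which have $c\neq0$. Every simple therefore has $\chi(S,S)>0$ and is spherical.

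For connected $J$, the classes of the simples form a basis of $K_0(N_J)$, which is the affine root lattice of $J$. They are real roots with pairwise nonpositive products, so they form a base. They have $Z<0$, which identifies the alcove. The general case is a product of these. Finally,
$$P(>0)=\{G\in D^{\le0}_{\mathcal C}:\operatorname{Hom}(G,S[-1])=0\text{ for all simples }S\text{ of }\mathcal A\}.\tag{3.1}$$
Since stability is open, the marked heart is locally constant for fixed $J$.

(c) First let $J=\{i\}$ and $m<z(\alpha_i)<m+1$. The simples are $S=\mathcal O_{C_i}(m)$ and $\mathcal O_{C_i}(m-1)[1]$. The condition in (3.1) reads $\operatorname{Hom}(G,\mathcal O_{C_i}(m-1))=0$. By (2.2),
$$T_S^{-1}s(z)=s(z'),\qquad z'=z-(z(\alpha_i)-m-1)(\alpha_i,\cdot).\tag{3.2}$$
So at $s(z)$ the sheet $s(\Omega_\Phi)$ meets the sheet $T_Ss(\Omega_\Phi)$, which lies over $s_i\Phi$.

Two sections of $\operatorname{Stab}$ over a connected set coincide if they agree at one point. Take a local section through any point of $M$, and cross the finitely many real walls through its image one at a time. By (3.2), the section agrees over each closed Weyl chamber with a $\mathsf B$-translate of $s(\Omega_\Phi)$. These translates glue over a ball whose size depends only on the point of $\Omega_*$. Hence $M$ is a covering. It is connected by (3.2). ∎

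### Chambers, residues and frames

A **chamber** $\tau$ of $M$ is a component of the preimage of an open Weyl chamber under $\operatorname{Im}z$. It is a translate $b\tau_0$ of the standard chamber $\tau_0$. It has a heart $\mathcal H_\tau=b\mathcal C$ and a basis $\alpha_i^\tau=b\alpha_i$.

A **residue** of type $J$ is a component of the preimage of the open star of a face of type $J$. The chambers in the residue of $\tau_0$ are its translates by twists in the $\mathcal O_{C_j}(m)$, $j\in J$. Each residue $r$ has a subcategory $N_r$, the corresponding translate of $N_J$.

A **frame** of $r$ is the marked heart, given by Proposition 3.1(b), of a point of $r$ over the central face. It has one *adjacent* chamber over each Weyl chamber of the star.

Put $L=\mathcal O_{C_*}$. For each chamber choose $b$ with $\tau=b\tau_0$, and put $L_\tau=bL$.

**Lemma 3.2.**

(a) *If $G\in\mathcal C\cap N_I$, then $\operatorname{Hom}(G,L)=0$. Either $\operatorname{Hom}^1(G,L)\ne0$, or $G\perp L$ and $c(G)=0$.*

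(b) *If $b\in\mathsf B$, $bL\in\mathcal C$ and $c(bL)=\alpha_*$, then $b\tau_0=\tau_0$.*

(c) *For a chamber $\tau$ of $r$, a frame of $r$ has $L_\tau\in\mathcal F$ if and only if it is adjacent to $\tau$.*

*Proof.* (a) The first claim follows from purity of $L$. If the support of $G$ contains a point $x\in C_*$, a surjection $G\to\mathcal O_x$ then embeds $\operatorname{Hom}^1(\mathcal O_x,L)\ne0$ in $\operatorname{Hom}^1(G,L)$. Otherwise the support misses $C_*$, so it contains no $C_i$.

(b) The functional $-(\alpha_*,\cdot)$ is regular dominant, so $b$ has trivial image in $W$. By purity, $bL$ is a line bundle on $C_*$.

For a spherical $G\in N_I$ and any line bundle $L'$ on $C_*$, purity and (a) show that $\operatorname{Hom}^{1-k}(G,L')\ne0$ exactly when $H^kG\ne0$. Therefore $b\mathcal O_{C_i}(m)$ is a sheaf for $i\in I$, and hence a line bundle on $C_i$. Taking cones, $b$ sends skyscrapers on $C_I$ to skyscrapers. It fixes those off $C_I$, so it also sends every $\mathcal O_{C_*}(m)$ to a sheaf. Thus $b\mathcal C=\mathcal C$, and $b\tau_0=\tau_0$.

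(c) We may take $\tau=\tau_0$. A marked simple $S$ of an adjacent frame has pure cohomology sheaves in degrees $-1,0$, supported on $C_I$. So $\operatorname{Hom}(L,S[-1])=\operatorname{Hom}(S,L)=0$, and $L\in\mathcal F$ by (3.1). Conversely, $\mathcal F$ lies in the heart of every adjacent chamber. Apply (b) to the adjacent chamber over the standard Weyl chamber. ∎

**Proposition 3.3.** *Let $h$ be a frame of a residue $r$. Then $h$ is tame, its orbit is the set of frames of $r$, and $r\simeq\mathcal X(h)$.*

*Proof.* Condition (T1) follows from Proposition 3.1(b). For (T2), the classes $c(S_i)$ in a finite type subset are linearly independent. Perturb $\operatorname{Im}z$ generically so that it is positive, respectively negative, on all of them. The resulting adjacent chamber $\tau$ has all these $S_i$, respectively all $S_i[-1]$, in its heart. By Lemma 3.2 and purity, $L_\tau$ is the required object.

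The frames of $r$ correspond to its sheets over the convex sets (alcove) $+\,i\,$(star). Crossing the alcove wall of a simple $S$ leads from $h$ to $T_S^{-1}h$ if $\operatorname{Im}Z(S)>0$, and to $T_Sh$ if $\operatorname{Im}Z(S)<0$. To check this, move slightly to a generic point of $\operatorname{Im}Z(S)=0$. There $S$ is still stable, and the claim is (3.2), applied in each of the two adjacent chambers. So the frames form one orbit.

Now cover $r$ by the components of the preimages, under $\operatorname{Re}z$, of the open stars of faces of alcoves. We call these components *pieces*. Their poset is $\mathcal X(h)$.

A piece covers a space homotopy equivalent to a finite ADE arrangement complement, and its monodromy is the action of pure braids by twists. By Brav and Thomas [BT, §3], a braid whose twist functor fixes all objects of an ADE configuration of 2-spherical objects is trivial. So each piece is simply connected, and it is contractible by Deligne's theorem [De]. Apply McCord's theorem. ∎

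## 4. Heights

We treat two settings simultaneously.

**Setting 1.** Fix a tame marked heart $h$. The chambers are the members of its orbit, and the residues are the elements of $\mathcal X(h)$. The frames of a residue $r$ of type $J$ are its chambers, with the marking restricted to $J$. Their marked simples generate $N_r$. A chamber $\tau$ has a heart $\mathcal H_\tau$ and a basis $\alpha_i^\tau=[S_i]$, $i\in\Sigma$, of $K_0(N)$, where classes are taken. Let $\ell^kG$ be the largest subobject of $H^kG$ in $\mathcal A$. Fix an $N$-brick $E$ with $H^kE\in N$ for all $k\ge0$.

**Setting 2.** Use the chambers, residues and frames of $M$, with $\Sigma=I$. The class of an object is $c(G)$, and $\ell^kG=H^kG$. Fix $E=L[m]$ with $m\ge0$. Assume that all tame marked hearts have (U). This will be proved in §5 using only Setting 1.

In both settings all restrictions of frames have (U), and $E$ is an $N_r$-brick for every $r$. By Lemma 2.1, whenever $E\in D^{\le0}$ for a frame,
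$$\operatorname{Hom}^1(H^0E,H^jE)=0\qquad(j<0).\tag{4.1}$$

Write $J_r$ for the type of $r$. The space $V_r=\operatorname{span}_{\mathbb R}\{\alpha_j^\tau:j\in J_r\}$ is positive definite. Each chamber of $r$ lies over a Weyl chamber in $V_r^*$. For $i\notin J_r$, the coefficient of $\alpha_i^\tau$ in $[\ell^k_\tau G]$ is the same for all chambers $\tau$ of $r$.

Over each Weyl chamber, a frame has an *adjacent* chamber, whose heart is its tilt at a torsion class contained in $N_r$. In Setting 2 this is Proposition 3.1(b). In Setting 1, twist along a reduced word and use (2.2), as in Lemma 2.2.

If a frame unwinds $(E,F)$ and $A=H^0E$ in that frame, then each adjacent $\tau$ satisfies
$$E\in D_\tau^{\le0},\qquad F\in D_\tau^{\ge0},\qquad H^0_\tau E=A/A'\ \text{ for some }A'\subset A\text{ in }N_r.\tag{4.2}$$

Let $\mathcal Y$ be the poset of residues $r$ such that $H^kE\in N_r$ for all $k>0$. For $r\in\mathcal Y$, let $v_r$ be the unique vector in $[H^0_\tau E]+V_r$ orthogonal to $V_r$. Its coefficients in the basis $\alpha^\tau$ do not depend on the chamber $\tau$ of $r$. They are nonnegative, because inverses of finite type Cartan matrices have nonnegative entries. Their sum is the **height** $\operatorname{ht}(r)$. Heights have bounded denominators.

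Call $r\in\mathcal Y$ **balanced** if no subresidue in $\mathcal Y$ has smaller height. Call it **strict** if every proper subresidue in $\mathcal Y$ has larger height.

**Lemma 4.1.** *Let $r$ be balanced. Take a frame of $r$ with $E\in D^{\le0}$, and put $A=H^0E$.*

(a) *The vector $v_r$ lies in the convex hull of the classes $[H_\tau^0E]$ for adjacent $\tau$. If $r$ is strict, it lies in the interior of this hull in $v_r+V_r$.*

(b) *Let $B$ lie in the heart of the frame. Suppose that $\operatorname{Hom}^1(A,B)=0$, and that $\operatorname{Hom}(A',B)=0$ for all $A'\subset A$ in $N_r$. Then $\chi(v_r,B)\ge0$. If $r$ is strict and equality holds, then $B\perp A/A'$ for all such $A'$.*

*Proof.* (a) Write $[H^0_\tau E]-v_r=\sum_{i\in J_r}t_i\alpha_i^\tau$. Let $r'$ be the residue of type $J_r\setminus\{i\}$ containing $\tau$. Then $v_{r'}-v_r$ is $t_i$ times a nonzero nonnegative vector. So $t_i\ge0$, and $t_i>0$ if $r$ is strict. Every functional on $V_r$ is dominant for some adjacent $\tau$. The claim follows from the separation theorem for convex sets.

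(b) The hypotheses give $\operatorname{Hom}^1(A/A',B)=0$. So $\chi(A/A',B)\ge0$, and (a) gives the inequality. In the strict case, equality forces $\chi(\cdot,B)$ to vanish on $v_r+V_r$. Now apply (2.1). ∎

**Lemma 4.2.** *Let $r$ be balanced, and suppose that $\chi(v_r,H^jE)\le0$ for all $j<0$. Then $r$ contains a chamber in which $H^0E$ has class $v_r$ and is a direct summand of $E$.*

*Proof.* If $r'\subset r$ lies in $\mathcal Y$, then $v_{r'}-v_r$ is nonnegative, by the argument for Lemma 4.1(a). So $v_{r'}=v_r$ if the heights agree. Passing to a minimal subresidue of the same height, we may assume that $r$ is strict.

Choose a frame as in Lemma 2.3. Let $R$ be the largest subobject of $A=H^0E$ in $N_r$. We show, by increasing induction on $j<0$, that $H^jE$ is orthogonal to $A$ and to every composition factor of $R$.

By induction and (2.3), no composition factor of $R$ has a nonzero map to $H^jE$. Lemma 4.1(b) and (4.1) then give $H^jE\perp A/A'$ for all $A'\subset R$. This proves the induction step.

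Now (2.3) for $j=0$ shows that $R$ has no simple subobject. So $R=0$, and the hull in Lemma 4.1(a) is a point. Hence $J_r=\varnothing$ and $v_r=[A]$. Since $A\perp\tau^{<0}E$, the object $A$ splits off. ∎

Let $p\in\mathcal Y$. A **source** of $p$ is a balanced $q\subset p$ such that
$$\chi(v_q,\alpha_i^\tau)<0\qquad\text{for all }i\in J_p\setminus J_q,$$
where $\tau$ is a chamber of $q$. An object $F$ is **positive at $r$** if $\ell^0F\in N_r$ and $H^kF\in N_r$ for all $k<0$.

**Lemma 4.3.** *Let $q$ be a source of $p$. Let $F$ be spherical, or an $N$-brick in Setting 1. If $F$ is positive at $p$ and $(E,F[1])$ is $N_p$-separated, then $F$ is positive at $q$.*

*Proof.* Otherwise, let $k\le0$ be least with $\ell^kF\notin N_q$. The pair $(E,F[k])$ is admissible for the frames of $q$. Choose a frame that unwinds it. In this frame put $A=H^0E$. Put $B=\ell^0(F[k])$ in Setting 1, and $B=H^0(F[k])$ in Setting 2.

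The object $B$ lies in $N_p$ and has no nonzero subobject in $N_q$. Its coefficients on $J_p\setminus J_q$ are nonnegative and not all zero; in Setting 2 this uses purity. So $\chi(v_q,B)<0$.

The maps
$$\operatorname{Hom}^1(A,B)\to\operatorname{Hom}^1(E,B)\to\operatorname{Hom}^1(E,F[k])$$
are injective. For the first, $\operatorname{Hom}(\tau^{<0}E,B)=0$. For the second, the cone of $B\to F[k]$ has lower phases than $E$. Their composite has image consisting of morphisms through $B[1]\in N_p$, and these vanish by separation. So $\operatorname{Hom}^1(A,B)=0$, and Lemma 4.1(b) gives $\chi(v_q,B)\ge0$, a contradiction. ∎

To compare sources, we need spherical objects $L_\tau\in\mathcal H_\tau$ outside $N_p$, one for each chamber $\tau$ of $p$, with the following properties.

* **(L1)** If $G\in D_\tau^{\le0}$, then $(G,L_\tau)$ is $N_p$-separated. Conversely, if this pair is $N_p$-separated and $H_\tau^kG\in N_p$ for $k>0$, then $[H_\tau^kG]=0$ for $k>0$.
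* **(L2)** If $G\in D_\tau^{\ge0}$ is spherical, then $(L_\tau,G)$ is $N_p$-separated.
* **(L3)** If $\tau$ and $\tau'$ lie over the same Weyl chamber and $L_{\tau'}\in\mathcal H_\tau$, then $\tau=\tau'$.

In Setting 2, use the objects of §3. In Setting 1, apply (T2) with $J=J_p$ and $\epsilon=1$ in one chamber, and transport the object by twists. In both settings the conclusion of Lemma 3.2(a) holds for $L_\tau$ and objects of $\mathcal H_\tau\cap N_p$.

This gives the first half of (L1). For the second half, suppose that $k>0$ is largest with $H^kG\not\perp L_\tau$. Then
$$0\ne\operatorname{Hom}^1(H^kG,L_\tau)=\operatorname{Hom}(\tau^{\ge k}G,L_\tau[1-k])\hookrightarrow\operatorname{Hom}(G,L_\tau[1-k]),$$
contrary to separation.

For (L2), the image of the induced map $L_\tau\to H^0G$ is a quotient of $L_\tau$ in $N_p$. In Setting 1 such a quotient is zero. In Setting 2 it is zero-dimensional, and $H^0G$ is pure.

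In Setting 2, (L3) is Lemma 3.2(b). In Setting 1, $L_\tau$ and $L_{\tau'}$ are isomorphic modulo $N_p$, and $L_\tau$ has no nonzero subobject or quotient in $N_p$. So $L_{\tau'}$ is filtered by $L_\tau$ and objects of $\mathcal H_\tau\cap N_p$. Their classes in $K_0(D)$ agree, so $L_\tau\cong L_{\tau'}$. An object $G\in N_p$ lies in $\mathcal H_\tau$ exactly when $\operatorname{Hom}^*(G,L_\tau)$ is concentrated in degree $1$. Thus $\tau$ and $\tau'$ have the same simples in $N_p$, and $\tau=\tau'$ by [BT].

**Lemma 4.4.** *Every $p\in\mathcal Y$ has at most one source.*

*Proof.* Let $q$ and $q'$ be sources. Using (U), choose a chamber $\tau$ of $q$ with $E\in D^{\le0}_\tau$. By (L1) and Lemma 4.3, $L_\tau[-1]$ is positive at $q'$. So some frame of $q'$ unwinds $(E,L_\tau)$. Let $\tau'$ be any chamber adjacent to it, and consider the truncation triangle
$$E'\to E\to Q=H^0_{\tau'}E.$$

We bound the class of $Q$ in the basis $\alpha^\tau$. Since $E'\in D_{\tau'}^{\le-1}$ and $L_\tau\in D_{\tau'}^{\ge0}$, property (L1) gives $[H^k_\tau E']=0$ for $k>0$. Hence $[H_\tau^kQ]=0$ for $k>0$, and $[H_\tau^0Q]\le[H_\tau^0E]$ coefficientwise.

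Next, $Q$ is filtered by spherical objects $G\in\mathcal H_{\tau'}$. These are simples in Setting 1. In Setting 2, $Q$ is pure, so we can take translates of line bundles on the curves. Lemma 4.3 applies to each $G[-2]$, and gives $H_\tau^kQ\in N_q$ for $k\le-2$.

Since $[Q]=\sum(-1)^k[H^k_\tau Q]$, the vector $v_q-[Q]\in V_p$ has nonnegative coefficients on $J_p\setminus J_q$. As $q$ is a source, $\chi(v_q,v_q-[Q])\le0$. Averaging over $\tau'$ by Lemma 4.1(a) gives
$$\chi(v_q,v_q-v_{q'})\le0.$$
Add the same inequality with $q$ and $q'$ exchanged. Since $V_p$ is positive definite, $v_q=v_{q'}$. The functional $-\chi(v_q,\cdot)\in V_p^*$ is interior to the face below $q$, so $q$ and $q'$ lie over the same face.

It remains to find a common chamber. By (L2), the pair $(L_{\tau'},L_\tau)$ is $N_p$-separated. So $L_{\tau'}\in D_\tau^{\le0}$, by (L1) and purity. By Lemma 4.3, $L_{\tau'}[-1]$ is positive at $q$. Hence some frame of $q$ unwinds $(L_{\tau'},L_{\tau'})$. It has an adjacent chamber over the same Weyl chamber as $\tau'$, and the heart of that chamber contains $L_{\tau'}$. By (L3) this chamber is $\tau'$. Thus $q=q'$. ∎

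Fix an object $F$ that is zero or as in Lemma 4.3, with $(E,F[1])$ being $N_r$-separated for every $r$. Let $\mathcal Z\subset\mathcal Y$ consist of the residues at which $F$ is positive. It is closed under passing to larger residues.

Build $\mathcal Z$ by adding residues in the lexicographic order of the *key* $(\operatorname{ht}(r),-|J_r|)$. The keys are well ordered, and distinct comparable residues have distinct keys. When $r$ is added, it is attached along the join $U(r)*B(r)$, where
$$U(r)=\{r'\supsetneq r:\operatorname{ht}(r')\le\operatorname{ht}(r)\},\qquad B(r)=\{r'\in\mathcal Z:r'\subsetneq r,\ \operatorname{ht}(r')<\operatorname{ht}(r)\}.$$
Call $r$ **critical** if it is balanced and $\chi(v_r,\alpha_i^\tau)\le0$ for all $i\in\Sigma$.

**Proposition 4.5.** *If $r\in\mathcal Z$ is not critical, then $U(r)*B(r)$ is contractible.*

*Proof.* *The upper part.* Larger residues correspond to finite type sets $J'\supsetneq J_r$. Put
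$$Y=\{i\in\Sigma\setminus J_r:\chi(v_r,\alpha^\tau_i)\ge0\}.$$
By positivity of inverse Cartan matrices, $J'$ belongs to $U(r)$ if $J'\subset J_r\cup Y$, and does not if $J'\cap Y=\varnothing$. So $J'\mapsto J'\cap(J_r\cup Y)$ retracts $U(r)$ onto the poset of finite type sets $J'$ with $J_r\subsetneq J'\subset J_r\cup Y$. This has two consequences.

(i) If $r\subset p$ and $Y\cap J_p\ne\varnothing$, the part of $U(r)$ contained in $p$ is contractible. Indeed, its retract has a largest element.

(ii) If some $i\in\Sigma$ has $\chi(v_r,\alpha_i^\tau)>0$, then $U(r)$ is contractible. Let $K$ be the union of the components of $J_r\cup Y$ that contain such an $i$. On each of them, the restriction of $v_r$ is nonnegative and its image under the Cartan matrix is nonnegative and nonzero. So $K$ is of finite type [Ka, Theorem 4.3]. The inclusions $J'\subset J'\cup K\supset J_r\cup K$ contract the retract.

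*The lower part.* We show by induction on $|J_p|$ that $B(p)$ is contractible whenever $p\in\mathcal Z$ is not balanced.

Let $q\subset p$ have least key among the subresidues in $\mathcal Y$. It is balanced, and it is a source by (i). By Lemma 4.3 it lies in $\mathcal Z$, hence in $B(p)$.

Build $B(p)$ in order of keys, starting from $q$. By Lemma 4.4, no other $r\in B(p)$ is a source. So either $r$ is not balanced and $B(r)$ is contractible by induction, or (i) applies. In both cases $r$ is attached along a contractible join. Thus $B(p)$ is contractible.

Together with (ii), this proves the proposition. ∎

## 5. Unwinding in affine type

**Theorem 5.1.** *Let $h$ be tame and $(E,F)$ admissible. The residues that contain a chamber unwinding $(E,F)$ form a subposet of $\mathcal X(h)$ whose inclusion is a homotopy equivalence. In particular, $h$ has property (U).*

*Proof.* For $m,n\ge0$, let $\mathcal X_{m,n}$ consist of the residues $r$ such that
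$$E_\phi\in N_r\ \text{ for }\phi\le-m,\qquad F_\phi\in N_r\ \text{ for }\phi\ge n+1.$$
These posets exhaust $\mathcal X(h)$.

For $m\ge1$, apply Setting 1 to $E[m]$ and $F[-n]$. Then $\mathcal Z=\mathcal X_{m,n}$, and its elements of height zero form $\mathcal X_{m-1,n}$.

Suppose that $r$ is critical of positive height. Then $\chi(v_r,v_r)\le0$, so by (T1) $v_r$ lies in the radical of $\chi$. By Lemma 4.2, $E$ has a nonzero direct summand in $N$. This is impossible for an $N$-brick.

So Proposition 4.5 shows that $\mathcal X_{m-1,n}\subset\mathcal X_{m,n}$ is a homotopy equivalence. By duality, so is $\mathcal X_{m,n-1}\subset\mathcal X_{m,n}$ for $n\geq1$. Hence $\mathcal X_{0,0}\subset\mathcal X(h)$ is a homotopy equivalence. Finally, by Lemma 2.2 applied to its frames, a residue lies in $\mathcal X_{0,0}$ exactly when it contains a chamber unwinding $(E,F)$. ∎

This justifies the assumption made in Setting 2.

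**Corollary 5.2.** *Every residue $r$ of $M$ is contractible.*

*Proof.* Choose a chamber $\tau$ and a frame $h$ of $r$, and apply Theorem 5.1 to $(L_\tau,L_\tau)$. By Lemma 3.2(c), the unwinding frames are those adjacent to $\tau$. There is exactly one for each alcove. Those whose alcoves contain a given face lie in one piece, because they are connected through $\tau$.

So the subposet in Theorem 5.1 is the face poset of the alcove decomposition of a Euclidean space, which is contractible. Apply Proposition 3.3. ∎

## 6. Proof of Theorem A for symmetric matrices

By Corollary 5.2 and McCord's theorem, $M$ is homotopy equivalent to the poset of its residues. For $m\ge0$, let $\mathcal Y_m$ be the poset $\mathcal Y$ of Setting 2 for $E=L[m]$. Take $F=0$. The posets $\mathcal Y_m$ exhaust all residues. In every chamber, the coefficient of $\alpha_*^\tau$ in $H^k_\tau L$ is $1$ for $k=0$ and zero otherwise.

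*The case $m\ge1$.* The elements of height zero form $\mathcal Y_{m-1}$. Suppose that $r$ is critical of positive height. The coefficient of $\alpha^\tau_*$ in $v_r$ is zero, so $\chi(v_r,\alpha_*^\tau)\le0$ as well. Thus Lemma 4.2 applies. Since $L$ is indecomposable, it is concentrated in degree $m$ in some chamber. This contradicts $H^0_\tau L\ne0$. So $\mathcal Y_{m-1}\subset\mathcal Y_m$ is a homotopy equivalence.

*The case $m=0$.* Let $r$ be critical. The classes of $H^jL$ for $j<0$ do not involve $\alpha_*^\tau$, so Lemma 4.2 applies again. It gives a chamber $\tau$ of $r$ with $L\in\mathcal H_\tau$ and
$$c(L)=v_r=\alpha_*^\tau+\sum_{i\in I}n_i\alpha_i^\tau,\qquad n_i\ge0.$$
Criticality gives
$$2=\chi(v_r,v_r)\le\chi(v_r,\alpha_*^\tau)=2-\sum n_i.$$
So all $n_i$ vanish, and $\tau=\tau_0$ by Lemma 3.2(b). Since $\alpha_*$ is orthogonal to no $\alpha_i$, we have $J_r=\varnothing$.

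Thus $\tau_0$ is the only critical element of $\mathcal Y_0$. By Proposition 4.5, $\mathcal Y_0$ is contractible.

It follows that $M$ is contractible. It covers $\Omega_*\simeq\Omega(\mathsf A)$, which is therefore aspherical. ∎

## 7. Symmetrizable matrices

Every symmetrizable $\mathsf A$ is the folding of a symmetric matrix $\tilde{\mathsf A}$ by a finite cyclic group $\mathsf G$ of automorphisms of its graph, with no edge inside an orbit [Lu, Proposition 14.1.2]. We choose the convention in which the simple roots of $\mathsf A$ are the images of those of $\tilde{\mathsf A}$ in the coinvariants. The simple reflections of $\mathsf A$ are the products of the simple reflections over the orbits.

We have $\Omega(\tilde{\mathsf A})^{\mathsf G}=\Omega(\mathsf A)$. Indeed, these products move any invariant point of the Tits cone into the fundamental chamber. An invariant set $J$ is of finite type exactly when its folding is. For such $J$, induction on root height shows that its roots map onto the roots of its folding.

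Realize $\mathsf G$ as the Galois group of an extension $k_1/k_0$ of number fields. In §3, choose the orientation invariantly and the points $c_{e,i}\in k_1$ equivariantly, with $\mathsf G$ fixing $*$. Then $\operatorname{Gal}(\overline{\mathbb Q}/k_0)$ acts semilinearly on $X$ and $D$, and fixes $L$. Its action on $M$ factors through $\mathsf G$, since a deck transformation that fixes $\tau_0$ pointwise is trivial.

The fixed set $M^{\mathsf G}$ covers $\Omega_*^{\mathsf G}\simeq\Omega(\mathsf A)$. So it suffices to prove the following.

**Proposition 7.1.** *Let $\mathsf H\subset\mathsf G$ be a subgroup. Let $Y$ be an $\mathsf H$-invariant piece, an $\mathsf H$-invariant residue, or $M$. Then $Y^{\mathsf H}$ is contractible.*

*Proof.* First note that if $E$ and $F$ are invariant, Proposition 4.5 also holds for the posets of invariant residues. The sets and retractions in its proof are invariant. The source of an invariant residue is invariant by Lemma 4.4. So the same induction applies.

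Now use induction on $|\mathsf H|$. The case of the trivial group has been proved. Choose $\mathsf H'\subset\mathsf H$ of prime index. By induction $Y^{\mathsf H'}$ is a contractible manifold, so by Smith theory $Y^{\mathsf H}$ is nonempty and connected. No real root vanishes on all invariant $y$. Hence $Y^{\mathsf H}$ meets some chamber $\tau$, which is then invariant.

*Pieces.* A piece is the universal cover of a space equivalent to a finite Coxeter arrangement complement, on which $\mathsf H$ acts by diagram automorphisms. The fixed part of that space is equivalent to the arrangement complement of the fixed Coxeter group. It is aspherical [De], and its fundamental group injects into that of the whole complement [Cr]. Therefore the connected cover $Y^{\mathsf H}$ is contractible.

*Residues.* For $g\in\mathsf H$, the object $gL_\tau$ is spherical, lies in $\mathcal H_\tau$ and has class $\alpha_*^\tau$. So it is $b\mathcal O_{C_*}(n_g)$, where $L_\tau=bL$. The map $g\mapsto n_g$ is a homomorphism to $\mathbb Z$, so $L_\tau$ is invariant. McCord's theorem identifies $Y^{\mathsf H}$ with the poset of invariant pieces. The proofs of Theorem 5.1 and Corollary 5.2 reduce this to the poset of invariant faces of alcoves. That poset is equivalent to the fixed affine subspace, so it is contractible.

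*The space $M$.* McCord's theorem identifies $M^{\mathsf H}$ with the poset of invariant residues. The argument of §6 contracts it. ∎

This completes the proof of Theorem A.

## 8. Elliptic root systems and singularities

*Proof of Theorem B.* Let $F$ now denote the real span of $R$, and let $a,b$ be the basis of its radical used in [Sat]. The domain $\tilde{\mathbb E}$ is the product of $\mathbb C$ with
$$\mathbb E=\{x\in\operatorname{Hom}_{\mathbb R}(F,\mathbb C):x(a)=1,\ \operatorname{Im}x(b)>0\},$$
and the hyperplanes $H_\alpha$ are pulled back from $\mathbb E$.

The quotient $R/\mathbb Ra$ is an irreducible affine root system [Sa1], reduced by assumption. Choose a base whose null root is a positive multiple of $b$, and lift it to $\beta_0,\dots,\beta_l\in R$. Let $(a_{ij})$ be its Cartan matrix. Under the reflections $s_{\beta_i}$, every root is conjugate to some $\beta_i+ta$.

The set $\{t:\beta_i+ta\in R\}\subset\mathbb Z$ contains $0$ and is closed under $(t,t')\mapsto2t-t'$. So it equals $k_i\mathbb Z$ for some $k_i\ge0$. The identity
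$$s_{\beta_i+k_ia}\,s_{\beta_i}(\beta_j)=\beta_j+a_{ij}k_ia$$
shows that $k_j$ divides $a_{ij}k_i$. Since $R$ spans $F$ and the diagram is connected, all $k_i$ are positive.

Thus the $\alpha_i=\beta_i/k_i$ are the simple roots of the affine generalized Cartan matrix $\mathsf A'=(a_{ij}k_i/k_j)$. Its open Tits cone is the half-space where the null root is positive. The hyperplanes $H_\alpha$ are exactly the hyperplanes $x(w\alpha_i)=n$ with $n\in\mathbb Z$. Therefore
$$\tilde{\mathbb E}\setminus\bigcup H_\alpha\cong\mathbb C\times\Omega(\mathsf A').$$
The group $\tilde W$ acts freely and properly discontinuously on this space [Sat, §2.3]. Apply Theorem A. ∎

*Proof of Corollary C.* (1) These groups are fundamental groups of finite-dimensional aspherical manifolds.

(2) We may assume that the root system is irreducible. Let $\mathsf A$ be its untwisted affine matrix, with null root $\delta$. The map $z\mapsto z(\delta)$ from $\Omega(\mathsf A)$ to the upper half-plane is trivialized by the real linear automorphisms of $\mathbb C$ that fix $1$. So its fibres are aspherical. They are coverings of the complements in question.

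(3) We use Looijenga's descriptions of these discriminant complements; see also [Al, §8] and [vdL]. For $\tilde E_l$, the complement has the homotopy type of the regular orbit space of the elliptic root system $E_l^{(1,1)}$ [Lo1].

For $T_{p,q,r}$, it is the part of the regular orbit space of the tree $T_{p,q,r}$ near the vertex of its partial compactification, where $\operatorname{Im}z$ lies far out in $\mathfrak T$ [Lo2, Lo3]. Dilating $\operatorname{Im}z$ preserves $\Omega(\mathsf A)$, so this part has the homotopy type of the whole regular orbit space. Theorem A applies in both cases. ∎
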